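\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\pa{\partial}
\def\e{\varepsilon}
\def\M{\mathcal M}
\def\D{\mathcal D}
\def\G{\mathcal G}
\def\F{\mathcal F}
\DeclareMathOperator{\im}{Im}

\title[Raman scattering prevents blow up]{Raman scattering prevents blow up for the one dimensional cubic-quintic NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Schr\"odinger equation with intrapulse Raman scattering
$$i\pa_tu+\pa_x^2u+\alpha|u|^2u+\beta|u|^4u=\gamma\,\pa_x(|u|^2)\,u$$
on the line. The Raman term is $L^2$ critical. It preserves the mass but not the energy. We prove that for every real $\gamma\neq0$ and all real $\alpha,\beta$, the equation is globally well posed in $H^1$ and in $L^2$ for data of any size, and that all solutions scatter when $\alpha=0$. In particular, an arbitrarily small Raman term removes every blow up solution of the focusing quintic equation, at every mass. The main new tool is a Galilean invariant Morawetz functional whose weight is a singular function of the cumulative mass.
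\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}

Let $\alpha,\beta,\gamma\in\R$. Our subject is the Cauchy problem
\begin{equation}\label{raman}
\left\{\begin{array}{l}
i\pa_tu+\pa_x^2u+\alpha|u|^2u+\beta|u|^4u=\gamma\,\pa_x(|u|^2)\,u,\qquad (t,x)\in\R\times\R,\\
u(0,x)=u_0(x).
\end{array}\right.
\end{equation}
For $\alpha>0$ and $\beta=0$, this is the basic model for the Raman effect on short pulses in optical fibers \cite{Go}, \cite{Ag}. The mass $\|u(t)\|_2^2$ is conserved, and the momentum is monotone:
\begin{equation}\label{shift}
\frac d{dt}P(u)=\gamma\int\big(\pa_x|u|^2\big)^2,\qquad P(u)=\im\int\bar u\,\pa_xu .
\end{equation}
This is the self-frequency shift observed in \cite{MM}. The equation is invariant under translations, phase rotations, Galilean transforms and the time reversal $u\mapsto\bar u(-t)$. For $\alpha=0$, it is also invariant under the $L^2$ critical scaling $u\mapsto\lambda^{1/2}u(\lambda^2t,\lambda x)$.

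When $\gamma\ne0$, the usual energy is not conserved. The mass is critical for the Raman term, so it does not control the lifespan given by the local theory. Global existence for large data is therefore a critical problem even when $\beta=0$.

\subsection{Known dynamics}

Three situations have been studied.

\smallskip
{\it (i) The Hamiltonian case $\gamma=0$.} Let $\alpha=0$. Dodson proved that all $L^2$ solutions scatter if $\beta<0$ \cite{D1}, and that the same holds below the ground state mass if $\beta>0$ \cite{D2}. The restriction on the mass is necessary. All $H^1$ solutions with negative energy blow up in finite time \cite{OgT}, and the singularity is described near the ground state in \cite{MR}.

\smallskip
{\it (ii) The Eckhaus equation.} For $\alpha=0$ and $\beta=\gamma^2/4$, an explicit change of unknown turns \eqref{raman} into the free equation \cite{Ku}, \cite{CD}.

\smallskip
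{\it (iii) Short times and small data.} Local well posedness in regular Sobolev spaces follows from \cite{HO}. For nonlinearities of the null gauge form $\pa_x(|u|^2)u$, see \cite{OT} for the local theory in $H^{1/2}$ and \cite{Ts}, \cite{KaT} for small global solutions. On the circle, the Raman term makes the problem ill posed in Sobolev spaces \cite{KiT}.

\smallskip
To our knowledge, for $\gamma\neq0$ and large data, it was not known in general whether solutions of \eqref{raman} are global. This includes the fiber model $\beta=0$, and the case $\beta>0$, $|\gamma|\ll1$, where one might expect blow up to persist.

\subsection{Statement of the result}

We settle the question for all values of the parameters.

\begin{Thm}[Global well posedness]\label{thmglobal}
Let $\gamma\neq0$ and $\alpha,\beta\in\R$. For every $u_0\in H^1(\R)$, \eqref{raman} has a unique solution $u\in\mathcal C(\R,H^1)$. If $\|u_0\|_2\le M$, then
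$$\|\pa_xu(t)\|_2\le Ce^{C|t|}\|\pa_xu_0\|_2,\qquad C=C(M,\alpha,\beta,\gamma).$$
For every $T>0$, the solution map extends to a map $L^2\to\mathcal C([-T,T],L^2)$ which is Lipschitz on bounded sets.
\end{Thm}

In the scale invariant case, we also obtain the long time behavior.

\begin{Thm}[Scattering at every mass]\label{thmscat}
Let $\gamma\neq0$, $\alpha=0$ and $\beta\in\R$. If $\|u_0\|_2\le M$, then
$$\|u\|_{L^6(\R\times\R)}\le C=C(M,\beta,\gamma),$$
and there exist $u_\pm\in L^2$ such that $\|u(t)-e^{it\pa_x^2}u_\pm\|_2\to0$ as $t\to\pm\infty$. If $u_0\in H^1$, then $\sup_t\|\pa_xu(t)\|_2\le C\|\pa_xu_0\|_2$.
\end{Thm}

For $\alpha>0$, perturbation theory predicts a soliton whose frequency drifts at a constant rate \cite{Go}. Our last statement shows that a solution cannot follow this law forever as a single coherent pulse. Define the spectral width
\begin{equation}\label{defd}
d(v)=\inf_{\zeta\in\R}\|\pa_xv-i\zeta v\|_2 .
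\end{equation}

\begin{Prop}[No coherent pulses]\label{propcoherent}
Let $\gamma\ne0$, and let $u\in\mathcal C(\R,H^1)$ solve \eqref{raman}. If $d(u(t_n))=o(t_n)$ along a sequence $t_n\to+\infty$, then
$$P(u(t_n))=o(t_n),\qquad \int_0^{t_n}\|u(t)\|_\infty^6\,dt=o(t_n).$$
In particular, no nonzero solution has an orbit which is precompact in $H^1$ up to translations in space and in frequency.
\end{Prop}

{\it Comments on the result}

\smallskip
{\it 1. The mechanism.} The Raman term dissipates no mass, and it scales like the quintic term. It prevents collapse because it forces a concentrated wave to accelerate, and an accelerated wave leaves mass behind. This agrees with the formal observation that uniformly accelerated Raman solitons carry an Airy tail of infinite mass \cite{AKL}.

\smallskip
{\it 2. Relation to earlier methods.} The change of unknown is the one of \cite{Ku}, \cite{CD}. The reduction to a compact solution follows \cite{KM}, \cite{Ke}, \cite{TVZ}. The combination of a long time Strichartz estimate with a truncated Morawetz estimate, and the division into the two cases of Section \ref{secend}, are due to Dodson \cite{D1}, \cite{D2}. His rigidity arguments use the conservation of energy, together with either a defocusing sign or the sharp Gagliardo--Nirenberg inequality. The functional of Section \ref{secmor} replaces both ingredients. It is a nonlinear version of the interaction Morawetz functional of \cite{PV}, \cite{CGT}, whose weight is an affine function of the cumulative mass.

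\smallskip
{\it 3. Limitations.} The constants come from a compactness argument and are not explicit. For $\alpha\neq0$, we do not determine the asymptotic behavior of general solutions. Third order dispersion and self-steepening are not included in \eqref{raman}. They break the Galilean invariance, which the proof uses.

\subsection{Strategy of the proof}

Write $\nu_v(x)=\int_{-\infty}^x|v|^2$ for the cumulative mass of $v$.

\smallskip
{\bf step 1} Change of unknown. For $\alpha=0$, \eqref{raman} is equivalent to a quintic equation $i\pa_t\phi+\pa_x^2\phi=b|\phi|^4\phi$. Outside the Eckhaus case, $b$ is a strictly monotone function of $\nu_\phi$. We prove an a priori $L^6$ bound in a class of such equations which is closed under weak limits.

\smallskip
{\bf step 2} Monotonicity. If $i\pa_tv+\pa_x^2v=Vv$ with $V$ real, then for every $\e>0$,
$$\frac d{dt}\int\frac{\im(\bar v\,\pa_xv)}{\e+\nu_v}\le\frac14\int V^2 .$$
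The right hand side does not depend on $\e$, while the total weight $\int|v|^2/(\e+\nu_v)$ diverges as $\e\to0$. Thus the far left tail of the wave can hardly be accelerated to the right. The center of mass is accelerated, because $b$ is monotone. For $\e$ small, the difference of the two velocities is a monotone Galilean invariant quantity, whatever the mass and the sign of $b$.

\smallskip
{\bf step 3} Compactness and rigidity. If the $L^6$ bound fails, there is a solution which is compact up to the symmetries. We apply the monotonicity to its low frequencies. This forces the solution to be regular and to spread. The monotonicity then shows that its width decreases, which is impossible.

\smallskip
Steps 1 and 2 occupy Sections \ref{secgauge} and \ref{secmor}, and step 3 occupies Sections \ref{seccomp} and \ref{secrig}. The theorems are deduced in Section \ref{secproof}.

\smallskip
\noindent{\bf Notations:} $\|\cdot\|_p$ is the norm of $L^p(\R)$, and $L^pL^q=L^p_tL^q_x$. We fix a smooth even function $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and we set $D=-i\pa_x$. The spectrum of a function is the support of its Fourier transform in $x$. We use the Strichartz estimates, including the pair $(4,\infty)$, and the local smoothing estimate; see \cite{Ca}. We also use
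\begin{equation}\label{gn}
\|f\|_\infty^3\le9\|f\|_1\|\pa_xf\|_2^2,
\end{equation}
which follows from $\|f\|_\infty^3\le3\int|f|^2|\pa_xf|$ and the Cauchy--Schwarz inequality.

\section{The gauged equation}\label{secgauge}

\subsection{Change of unknown}

After multiplying $u$ by a constant and possibly changing $x$ into $-x$, we assume that $\gamma=-1$. Let $\sigma=\frac14-\beta$ and
$$\phi=\G u=e^{\nu_u/2}u .$$

\begin{Lemma}[Gauge transform]\label{lemgauge}
The map $\G$ is a bijection of $H^k$ for every integer $k\ge0$. Both $\G$ and $\G^{-1}$ are Lipschitz on bounded sets, and $\|\pa_x\G u\|_2\sim\|\pa_xu\|_2$ with constants depending only on $\|u\|_2$. A function $u\in\mathcal C(I,H^1)$ solves \eqref{raman} if and only if $\phi=\G u$ solves
\begin{equation}\label{gauged}
i\pa_t\phi+\pa_x^2\phi=\F(\phi):=\sigma\frac{|\phi|^4\phi}{(1+\nu_\phi)^2}-\alpha\frac{|\phi|^2\phi}{1+\nu_\phi}.
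\end{equation}
\end{Lemma}

\begin{proof}
We have $1+\nu_\phi=e^{\nu_u}$, so $\G^{-1}\phi=(1+\nu_\phi)^{-1/2}\phi$. The Lipschitz bounds follow from $\|\nu_f-\nu_g\|_\infty\le\|f+g\|_2\|f-g\|_2$ and the Leibniz rule. Since $\G$ commutes with translations, the $L^2$ Lipschitz bounds give the comparison of the derivatives.

For either equation, the local conservation of mass gives $\pa_t\nu_u=-2\im(\bar u\pa_xu)$. Hence, in $H^{-1}$,
\begin{align*}
e^{-\nu_u/2}(i\pa_t+\pa_x^2)\phi
&=(i\pa_t+\pa_x^2)u+\Big(-i\im(\bar u\pa_xu)+\bar u\pa_xu+\tfrac12\pa_x|u|^2+\tfrac14|u|^4\Big)u\\
&=(i\pa_t+\pa_x^2)u+\pa_x(|u|^2)u+\tfrac14|u|^4u .
\end{align*}
The equivalence follows.
\end{proof}

On bounded sets of $L^2$,
\begin{equation}\label{lip}
\|\F(\phi)-\F(\psi)\|_2\lesssim(a^4+|\alpha|a^2)\|\phi-\psi\|_2,\qquad a=\|\phi\|_\infty+\|\psi\|_\infty .
\end{equation}
By the usual contraction argument, \eqref{gauged} has a unique maximal solution in $\mathcal C(I,L^2)\cap L^4_{loc}(I,L^\infty)$ for each $L^2$ datum. It conserves the mass, and it can be continued as long as its $L^4L^\infty$ norm is finite. Applying \eqref{lip} and Gronwall's lemma to $\phi$ and its translates gives
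\begin{equation}\label{hone}
\|\pa_x\phi(t)\|_2\le\|\pa_x\phi(0)\|_2\exp\Big(C\Big|\int_0^t\big(\|\phi\|_\infty^4+|\alpha|\|\phi\|_\infty^2\big)\Big|\Big).
\end{equation}
For $k\ge1$, $\F$ is locally Lipschitz on $H^k$, and $\|\F(\phi)\|_{H^k}\le C(\|\phi\|_{H^1})\|\phi\|_{H^k}$. So $H^k$ data give solutions in $\mathcal C(I,H^k)$, with continuous dependence.

\subsection{The a priori bound}

\begin{Def}\label{defsol}
Let $\Lambda\ge1$. A $\Lambda$-solution on an interval $I$ is a function $\phi\in\mathcal C(I,L^2)\cap L^6_{loc}(I,L^6)$ such that $\|\phi(t)\|_2^2\le\Lambda$ and
\begin{equation}\label{eqb}
i\pa_t\phi+\pa_x^2\phi=b|\phi|^4\phi,
\end{equation}
for some real functions $b,q\in L^\infty(I\times\R)$ which satisfy, for almost every $t$,
\begin{equation}\label{structure}
|b|\le\Lambda,\qquad\pa_xb=-q|\phi|^2,\qquad\Lambda^{-1}\le q\le\Lambda,\qquad {\rm Var}_x\,q(t,\cdot)\le\Lambda .
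\end{equation}
Here ${\rm Var}_x$ is the total variation.
\end{Def}

No sign is imposed on $b$. Set $S(\phi;J)=\int_J\int_\R|\phi|^6$. By the Strichartz estimates,
\begin{equation}\label{strich}
\|\phi\|_{L^4(J,L^\infty)}\lesssim_\Lambda1+S(\phi;J)^{5/6}.
\end{equation}
In particular the right hand side of \eqref{eqb} is locally in $L^1L^2$, and the mass is conserved. Both theorems rest on the following estimate.

\begin{Prop}[A priori bound]\label{propmain}
Every $\Lambda$-solution on an interval $I$ satisfies $S(\phi;I)\le C(\Lambda)$.
\end{Prop}

Sections \ref{secmor}, \ref{seccomp} and \ref{secrig} contain its proof. In these sections $\Lambda$ is fixed, and constants may depend on it.

\section{A nonlinear Morawetz functional}\label{secmor}

Let $0<\e\le1$. For $v\in H^1$ of mass $m=\|v\|_2^2$, we write
$$\rho=|v|^2,\qquad p=\im(\bar v\,\pa_xv),\qquad y=\e+\nu_v,\qquad w=\frac\rho y,$$
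and
\begin{equation}\label{defM}
\M(v)=\int\Big(L-\frac1y\Big)p\,dx,\qquad L=L(m)=\int_0^1\frac{ds}{\e+sm}.
\end{equation}
Since $\int w=\log(1+m/\e)=Lm$, we have
\begin{equation}\label{galilean}
\M(e^{i\zeta x}v)=\M(v)\qquad\mbox{for all }\zeta\in\R .
\end{equation}
Note that $L$ is decreasing in $m$, that $L\le1/\e$, and that $L(m)\to\infty$ as $\e\to0$.

\begin{Lemma}[Morawetz identity]\label{lemmor}
There is $C=C(\e,\Lambda)$ such that $|\M(v)|\le Cd(v)$ whenever $m\le\Lambda$. Let $v\in\mathcal C(J,H^3)$ have mass at most $\Lambda$ and solve
$$i\pa_tv+\pa_x^2v=Vv+r,$$
with $V,r\in L^1(J,H^1)$ and $V$ real. Then $\M(v(t))$ is absolutely continuous, and
\begin{equation}\label{identity}
\Big|\frac d{dt}\M(v)-\int(\pa_xw)^2+\int V\pa_xw-L\int V\pa_x\rho\Big|\le Cd(v)\|r\|_2 .
\end{equation}
\end{Lemma}

\begin{proof}
{\bf step 1} Bounds on $\M$ and its differential. Clearly $|\M(v)|\le C\|\pa_xv\|_2$, and $\M$ is $\mathcal C^1$ on $H^1$. After one integration by parts,
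$$\M'(v)\eta=2\int\Big(L-\frac1y\Big)\im(\bar\eta\pa_xv)-\int\frac\rho{y^2}\im(\bar v\eta)+\int\Big(L'(m)\,\dot\nu(+\infty)+\frac{\dot\nu}{y^2}\Big)p,$$
where $\dot\nu(x)=2\,{\rm Re}\int_{-\infty}^x\bar v\eta$. Since $\|\rho\|_\infty\le2\|v\|_2\|\pa_xv\|_2$, this gives $|\M'(v)\eta|\le C\|\pa_xv\|_2\|\eta\|_2$. By \eqref{galilean}, we may replace $\|\pa_xv\|_2$ by $d(v)$ in both bounds.

\smallskip
{\bf step 2} Computation of the derivative. We have $v\in W^{1,1}_{loc}(J,H^1)$, so the chain rule applies. The contribution of $r$ is bounded by step 1. The other terms in $\pa_tv$ contribute
$$\pa_ty=-2p,\qquad\pa_tp=-\pa_x\big(2|\pa_xv|^2-\tfrac12\pa_x^2\rho\big)-\rho\,\pa_xV,$$
and do not change $m$. They contribute $L\int V\pa_x\rho$ to the derivative of $L\int p$. Using $\rho|\pa_xv|^2=p^2+\frac14(\pa_x\rho)^2$, their contribution to the derivative of $-\int p/y$ is
$$\int\frac{2\rho|\pa_xv|^2-\frac12\rho\pa_x^2\rho-2p^2}{y^2}+\int w\,\pa_xV=\frac12\int\frac{(\pa_x\rho)^2-\rho\,\pa_x^2\rho}{y^2}-\int V\pa_xw .$$
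Now $\pa_xy=\rho$ and $\pa_x\rho/y=\pa_xw+w^2$. An integration by parts gives
$$\frac12\int\frac{(\pa_x\rho)^2-\rho\,\pa_x^2\rho}{y^2}=\int\frac{\pa_x\rho}y\Big(\frac{\pa_x\rho}y-w^2\Big)=\int(\pa_xw+w^2)\pa_xw=\int(\pa_xw)^2 .$$
This proves \eqref{identity}.
\end{proof}

Until the end of Section \ref{secrig}, we fix $\e=\e(\Lambda)$ so small that
\begin{equation}\label{choice}
L(\Lambda)\ge3\Lambda^3 .
\end{equation}

\begin{Lemma}[Coercivity]\label{lemcoer}
There are $c,C>0$, depending only on $\Lambda$, with the following property. Let $\phi$ be a $\Lambda$-solution on a compact interval, let $A>0$, and set
$$v=\chi(D/A)\phi,\qquad r=\chi(D/A)(b|\phi|^4\phi)-b|v|^4v .$$
If $\|\phi-v\|_{L^\infty L^2}\le c$, then
$$\frac d{dt}\M(v)\ge c\big\|\pa_x|v|^2\big\|_2^2-Cd(v)\|r\|_2 .$$
\end{Lemma}

\begin{proof}
We apply Lemma \ref{lemmor} with $V=b\rho^2$. The functions $V$ and $r$ are in $L^1H^1$, because $\|\pa_xb\|_2\lesssim\|\phi\|_\infty$. First,
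$$\Big|\int V\pa_xw\Big|\le\frac12\|\pa_xw\|_2^2+\frac{\Lambda^2}2\int\rho^4 .$$
Next, by \eqref{structure} and $|\phi|^2\ge\frac12\rho-|\phi-v|^2$,
$$\int V\pa_x\rho=\frac13\int q|\phi|^2\rho^3\ge\frac1{6\Lambda}\int\rho^4-\|\phi-v\|_2^2\|\rho\|_\infty^3 .$$
By \eqref{choice}, the terms in $\int\rho^4$ have a nonnegative sum. Hence
$$\frac d{dt}\M(v)\ge\frac12\|\pa_xw\|_2^2-\frac1\e\|\phi-v\|_2^2\|\rho\|_\infty^3-Cd(v)\|r\|_2 .$$
By \eqref{gn}, $\int w^4\le9\|w\|_1^2\|\pa_xw\|_2^2\lesssim\|\pa_xw\|_2^2$. Since $\pa_x\rho=y(\pa_xw+w^2)$, we obtain
$$\|\rho\|_\infty^3\lesssim\|\pa_x\rho\|_2^2\lesssim\|\pa_xw\|_2^2 .$$
The lemma follows for $c$ small.
\end{proof}

\section{Reduction to a compact solution}\label{seccomp}

The goal of this section is the following statement. A $\Lambda$-solution is not determined by its initial datum, so we use weak limits in place of the usual stability theory.

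\begin{Prop}[Compact solution]\label{propcompact}
Assume that Proposition \ref{propmain} is false. Then there are a nonzero $\Lambda$-solution $\phi$ on $[0,\infty)$, times $0=t_0<t_1<\dots\to\infty$, numbers $0<N_k\le1$ and $\xi_k\in\R$, and a nonincreasing function $\omega$ with $\omega(R)\to0$ as $R\to\infty$, with the following properties. For $I_k=[t_k,t_{k+1}]$,
\begin{equation}\label{param}
S(\phi;I_k)=1,\qquad|I_k|\sim N_k^{-2},\qquad|\xi_{k+1}-\xi_k|\lesssim N_k .
\end{equation}
For $t\in I_k$ and $R>0$,
\begin{equation}\label{tail}
\|\hat\phi(t)\|_{L^2(|\xi-\xi_k|\ge RN_k)}\le\omega(R),
\end{equation}
and half of the mass of $\phi(t)$ lies in an interval of length $\lesssim N_k^{-1}$.
\end{Prop}

\subsection{Weak limits and decoupling}

Let $G_0$ be the group of transformations
$$\phi\mapsto\lambda^{1/2}e^{i(\theta+\zeta x-\zeta^2t)}\phi\big(\lambda^2t,\lambda(x-x_0-2\zeta t)\big).$$
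We call $\lambda$ the scale and $\zeta$ the boost. The group $G_0$ acts unitarily on data at $t=0$, and a divergent sequence in $G_0$ tends weakly to zero for this action. Let $G$ be the group generated by $G_0$ and the time translations. It preserves free solutions, $\Lambda$-solutions and the norm of $L^6(\R^2)$.

We use the linear profile decomposition of \cite{CK}, \cite{BV}, in the form given in \cite{TVZ}. Let $\psi_n$ be free solutions, bounded in $L^2$. Along a subsequence, there are free solutions $\psi^j$ and elements $g_n^j\in G$ such that $(g_n^j)^{-1}g_n^k$ diverges in $G$ for $j\ne k$, and
\begin{equation}\label{profiles}
\begin{gathered}
(g_n^j)^{-1}\psi_n\rightharpoonup\psi^j,\qquad\sum_j\|\psi^j\|_2^2\le\limsup_n\|\psi_n\|_2^2,\\
\lim_{l\to\infty}\limsup_n\Big\|\psi_n-\sum_{j\le l}g_n^j\psi^j\Big\|_{L^6(\R^2)}=0 .
\end{gathered}
\end{equation}
By density of the compactly supported continuous functions, the divergence implies
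\begin{equation}\label{ortho}
\|g_n^jf\cdot g_n^kf'\|_{L^3(\R^2)}\to0\qquad\mbox{for }j\ne k\mbox{ and }f,f'\in L^6(\R^2).
\end{equation}
We write $\D H(t)=-i\int_{-\infty}^te^{i(t-s)\pa_x^2}H(s)\,ds$.

\begin{Lemma}[Weak limits]\label{lemweak}
Let $\phi_n$ be $\Lambda$-solutions on compact intervals $J_n$, with $S(\phi_n;J_n)$ bounded. Outside $J_n$, extend $\phi_n$ by the free flow and $b_n,q_n$ by zero. Let $\psi_n$ be the free solution which equals $\phi_n$ before $J_n$. Along a subsequence, the endpoints of $J_n$ converge in $[-\infty,\infty]$ to those of a possibly empty open interval $J$, and:
\begin{itemize}
\item $\psi_n\rightharpoonup\psi$ in $L^2$, and $b_n\rightharpoonup b$ weakly-$*$ in $L^\infty$;
\item $\phi_n\to U$ in $L^s_{loc}(\R^2)$ for $s<6$, and $\phi_n(s_n)\rightharpoonup U(s_\infty)$ in $L^2$ whenever $s_n\to s_\infty\in\R$;
\item $U=\psi+\D(b|U|^4U)\in L^6(\R^2)$ has mass $\|\psi\|_2^2$ and is a $\Lambda$-solution on $J$.
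\end{itemize}
\end{Lemma}

\begin{proof}
We have $\phi_n=\psi_n+\D(b_n|\phi_n|^4\phi_n)$. By \eqref{strich}, the source is bounded in $L^1L^2$ and in $L^{6/5}(\R^2)$. By local smoothing, $\phi_n$ is bounded in $L^2_tH^{1/2}_{loc}$. Also, $\pa_t\phi_n$ is bounded in $L^1_{loc}H^{-2}$. So a subsequence converges in $L^2_{loc}(\R^2)$, hence in $L^s_{loc}$ for $s<6$.

We extract weak limits of $\psi_n,b_n,q_n$. The sources converge weakly in $L^{6/5}$ to $b|U|^4U$. Testing Duhamel's formula against free solutions, which belong to $L^6(\R^2)$, gives the formula for $U$ and the weak convergence of $\phi_n(s_n)$. Since $b$ is real, the mass of $U$ is constant, and it equals $\|\psi\|_2^2$ by letting $t\to-\infty$. Finally, \eqref{structure} passes to the limit on $J$, because $|\phi_n|^2\to|U|^2$ in $L^1_{loc}$ and the bounds on $b$, $q$ and ${\rm Var}_x\,q$ are weakly-$*$ closed.
\end{proof}

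\begin{Lemma}[Decoupling]\label{lemdec}
In Lemma \ref{lemweak}, assume that $S(\phi_n;J_n)=\Sigma$ is independent of $n$ and that \eqref{profiles} holds. Let $U^j$ and $J^j$ be the limits given by Lemma \ref{lemweak} for $(g_n^j)^{-1}\phi_n$, along a common subsequence. Then
$$\Sigma=\sum_jS(U^j;J^j).$$
\end{Lemma}

We prove this lemma in Appendix A.

\subsection{Proof of Proposition \ref{propcompact}}

For $0\le m\le\Lambda$, let $\mathcal S(m)$ be the supremum of $S(\phi;I)$ over all $\Lambda$-solutions of mass at most $m$. The Strichartz estimates and a continuity argument give $\delta_0>0$ such that, for $0\in J$,
\begin{equation}\label{small}
\|e^{it\pa_x^2}\phi(0)\|_{L^6(J\times\R)}=\delta\le\delta_0\quad\Longrightarrow\quad\|\phi\|_{L^6(J\times\R)}\le2\delta .
\end{equation}
In particular $\mathcal S(m)\lesssim m^3$ for small $m$. We assume that $\mathcal S(\Lambda)=\infty$ and set
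$$m_*=\inf\{m:\ \mathcal S(m)=\infty\}>0 .$$
A {\it critical sequence} is a sequence of $\Lambda$-solutions on intervals $I^n\ni0$ such that $\limsup\|\phi_n\|_2^2\le m_*$ and $S(\phi_n;I^n\cap\R_\pm)\to\infty$ for both signs. Such sequences exist by time translation. A {\it critical solution} is a $\Lambda$-solution of mass $m_*$ on an open interval $I\ni0$ such that $S(\phi;I\cap\R_\pm)=\infty$ for both signs. For a nonzero $\Lambda$-solution, define $t_k(\phi)$, when it exists, by $\int_0^{t_k}\|\phi\|_6^6\,dt=k\in\mathbb Z$.

\smallskip
{\bf step 1} Compactness of the data. {\it For a critical sequence, there are $g_n\in G_0$ such that a subsequence of $(g_n^{-1}\phi_n)(0)$ converges in $L^2$ to a function of mass $m_*$.}

Decompose $\psi_n=e^{it\pa_x^2}\phi_n(0)$ as in \eqref{profiles}. For each $k\ge1$, Lemma \ref{lemdec} on $[0,t_k(\phi_n)]$ gives $k\le\sum_j\mathcal S(\|\psi^j\|_2^2)$. So this sum is infinite. Since $\mathcal S(m)\lesssim m^3$ for small $m$, some $\psi^j$ has mass at least $m_*$. By \eqref{profiles}, its mass is $m_*$ and $(g_n^j)^{-1}\psi_n\to\psi^j$ strongly. Thus
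$$g_n^{-1}\psi_n=\psi^j(\cdot+s_n)+o_{L^2}(1)$$
for some $g_n\in G_0$ and $s_n\in\R$. If $s_n\to\pm\infty$ along a subsequence, then $\psi_n\to0$ in $L^6(\R_\pm\times\R)$, which contradicts \eqref{small}. So $s_n$ is bounded, and the claim follows.

\smallskip
{\bf step 2} Compactness of the solutions. {\it Let $\phi_n$ be a critical sequence such that $\phi_n(0)$ converges in $L^2$. Along a subsequence, there is a critical solution $\phi$ such that $t_k(\phi_n)\to t_k(\phi)$ for all $k$, and $\phi_n\to\phi$ in $L^2$ locally uniformly on the lifespan of $\phi$.}

By step 1, the limit of the data has mass $m_*$. Here \eqref{profiles} holds with a single profile and $g_n^1={\rm Id}$. Apply Lemmas \ref{lemweak} and \ref{lemdec} on $[0,t_k(\phi_n)]$ for each $k\ge1$. We obtain $t_k=\lim t_k(\phi_n)\in[0,\infty]$ and $\Lambda$-solutions $U_k$ of mass $m_*$ with $S(U_k;(0,t_k))=k$.

For $0\le t<t_k$, $U_k(t)$ is the weak limit of $\phi_n(t)$. So $U_{k+1}$ extends $U_k$, and $0<t_k<t_{k+1}$. Together with the same construction for negative times, this defines $\phi$. The weak convergence $\phi_n(s_n)\rightharpoonup\phi(s_\infty)$ is strong because the masses converge. This gives the local uniform convergence.

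\smallskip
{\bf step 3} The parameters. By steps 1 and 2, there is a critical solution $\phi$. Let $t_k=t_k(\phi)$ and $I_k=[t_k,t_{k+1}]$. Any sequence of time translates of $\phi$ is a critical sequence. By step 1, we can choose $g_k\in G_0$ so that the data of the critical solutions
$$\phi^k=g_k^{-1}\phi(t_k+\cdot)$$
lie in a compact set $\mathcal K\subset L^2$ of functions of mass $m_*$. Let $N_k$ and $\xi_k$ be the scale and the boost of $g_k$.

By step 2, $t_1(\phi^k)=N_k^2|I_k|\sim1$, and the set $\{\phi^k(s):\ k\in\mathbb Z,\ 0\le s\le t_1(\phi^k)\}$ is precompact in $L^2$. This gives \eqref{tail} and the concentration in space. The functions $\phi^k(t_1(\phi^k))$ and $\phi^{k+1}(0)$ lie in this set. They differ by an element of $G_0$ with boost $(\xi_{k+1}-\xi_k)/N_k$. These elements must stay bounded, which proves \eqref{param}.

\smallskip
{\bf step 4} Reduction to $N_k\le1$. Let $k_n$ maximize $N_k$ over $|k|\le n$. After extraction and possibly a time reversal, $k_n\le0$. Let $\tilde\phi$ be a limit of $\phi^{k_n}$ as in step 2. For fixed $k\geq0$ and $n\ge k$, the function $\phi^{k_n}(t_k(\phi^{k_n}))$ is the image of a point of $\mathcal K$ by an element of $G_0$ of scale $N_{k_n+k}/N_{k_n}\le1$. These functions converge, so the elements of $G_0$ stay bounded.

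Thus $\tilde\phi(t_k(\tilde\phi))\in\tilde g_k\mathcal K$, where $\tilde g_k$ has scale at most $1$. Step 3 applies to $\tilde\phi$ with these $\tilde g_k$, $k\ge0$. Since $|I_k|\gtrsim1$, the solution $\tilde\phi$ is defined on $[0,\infty)$. Proposition \ref{propcompact} is proved.\qed

\section{Rigidity}\label{secrig}

Let $\phi$ be given by Proposition \ref{propcompact}. We derive a contradiction. Constants may now depend on $\phi$. We write
$$V=b|\phi|^4,\qquad F=V\phi,\qquad B_j=100^j\quad(j\in\mathbb Z).$$

\subsection{A bilinear estimate}

The following estimate is proved by the method of \cite{PV}; see also \cite{IT}. Its constant does not depend on the real potential or on the length of the interval.

\begin{Lemma}\label{lembil}
Let $\psi_1,\psi_2\in\mathcal C(J,L^2)$ solve
$$(i\pa_t+\pa_x^2)\psi_1=V\psi_1+H_1,\qquad(i\pa_t+\pa_x^2)\psi_2=H_2,$$
with $V$ real and $V\psi_1,H_1,H_2\in L^1L^2$. Assume that, for some fixed $\zeta$ and $\lambda>0$, $\psi_1$ has spectrum in $\{|\xi-\zeta|\le\lambda\}$ and $\psi_2$ has spectrum in $\{|\xi-\zeta|\ge2\lambda\}$. Then
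$$\lambda^{1/2}\|\psi_1\psi_2\|_{L^2(J\times\R)}\lesssim\prod_{i=1,2}\big(\|\psi_i\|_{L^\infty L^2}+\|H_i\|_{L^1L^2}\big).$$
\end{Lemma}

\begin{proof}
Sharp frequency cutoffs of $\psi_2$ do not increase the right hand side. So we may assume that the spectrum of $\psi_2$ is bounded and lies on one side of $\zeta$. Let $p_i=\im(\bar\psi_i\pa_x\psi_i)$ and $Z=\psi_2\bar\psi_1$. The local conservation of mass gives
$$\frac d{dt}\int\nu_{\psi_1}|\psi_2|^2=2\int\big(|\psi_1|^2p_2-|\psi_2|^2p_1\big)+O\big(\|\psi_1\|_2\|H_1\|_2\|\psi_2\|_2^2+\|\psi_1\|_2^2\|\psi_2\|_2\|H_2\|_2\big).$$
The integral on the right equals $\im\int\bar Z\pa_xZ=\int\xi|\hat Z|^2$. It has a fixed sign, and its modulus is at least $\lambda\|Z\|_2^2$. It remains to integrate in time.
\end{proof}

\subsection{Long time control of the high frequencies}

Let $n\ge1$, $J=[0,t_n]$ and $K=\sum_{k<n}N_k$. Let $A=B_{j_*}$ satisfy
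\begin{equation}\label{condA}
K\le A,\qquad|\xi_k|\le A/10\quad\mbox{for }k<n .
\end{equation}
For $j\le j_*$, we choose a step function $\zeta_j(t)$ on $J$, with $O(K/B_j)$ jumps, such that
$$|\zeta_j(t)-\xi_k|\le B_j/10\qquad\mbox{for }t\in[t_k,t_{k+1}).$$
We take $\zeta_j=0$ if this is allowed, as it is for $j=j_*$. Otherwise we start from $\xi_0$, and reset $\zeta_j$ to $\xi_k$ each time the condition would fail. The number of jumps is then bounded by \eqref{param}. Set
$$\Pi_j=\chi\Big(\frac{D-\zeta_j(t)}{B_j}\Big),\qquad\ell_j=\Pi_j\phi,\qquad h_j=\phi-\ell_j .$$
On a subinterval of $J$, we consider the quantities
\begin{gather*}
\tau_j=\|h_j\|_{L^\infty L^2},\qquad W_j=\int\|\ell_j\|_\infty^6\,dt,\qquad a_j=\int\|h_j\|_\infty^4\,dt,\\
e_j=\big\||\phi|^4h_j\big\|_{L^1L^2},\qquad f_j=\|(1-\Pi_j)F\|_{L^1L^2},\qquad E_j=a_j+e_j+f_j .
\end{gather*}
All of them except $\tau_j$ are additive functions of the interval. The operators $\Pi_j$ are uniformly bounded on $L^2$ and on $L^\infty$, and $\ell_j=\Pi_j\ell_{j_*}$ for $j<j_*$. With \eqref{strich} and Bernstein's inequality, this gives
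\begin{equation}\label{trivial}
W_j\lesssim W_{j_*},\qquad E_j(I_k)\lesssim1,\qquad\|\ell_j\|_\infty\lesssim B_j^{1/2}.
\end{equation}

\begin{Lemma}[From one scale to the next]\label{lemstep}
On an interval where $\zeta_j$ and $\zeta_{j-1}$ are constant,
\begin{align}
a_j&\lesssim(\tau_j+f_j)^4,\label{esta}\\
e_j&\lesssim(1+E_{j-1})\Big(\frac{W_{j-1}}{B_j}\Big)^{1/2}(\tau_j+f_j)+a_{j-1}\tau_j,\label{este}\\
f_j&\lesssim e_{j-1}+\Big(a_{j-1}+\frac{W_{j-1}}{B_j}\Big)\tau_{j-1}+\frac{\|\ell_{j-1}\|_{L^\infty L^\infty}}{B_j^{1/2}}\,\frac{W_{j-1}}{B_j}.\label{estf}
\end{align}
\end{Lemma}

\begin{proof}
The bound \eqref{esta} is the Strichartz estimate. For the other two, write $\ell=\ell_{j-1}$, $h=h_{j-1}$ and $B=B_j$. Note that $|\zeta_j-\zeta_{j-1}|\le B/5$.

\smallskip
{\bf step 1} Proof of \eqref{este}. Since $|\phi|^4\lesssim|\ell|^4+|h|^4$, H\"older's inequality gives
$$e_j\lesssim W_{j-1}^{1/2}\|\ell h_j\|_{L^2L^2}+a_{j-1}\tau_j .$$
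We have $(i\pa_t+\pa_x^2)\ell=V\ell+H_1$, where $H_1=Vh-(1-\Pi_{j-1})F$ satisfies $\|H_1\|_{L^1L^2}\lesssim E_{j-1}$. Apply Lemma \ref{lembil} to $\psi_1=\ell$ and $\psi_2=h_j$, with $\zeta=\zeta_{j-1}$ and $\lambda=B/4$.

\smallskip
{\bf step 2} Proof of \eqref{estf}. First, $|F-b|\ell|^4\ell|\lesssim|\phi|^4|h|+|h|^5$. This term contributes $e_{j-1}+a_{j-1}\tau_{j-1}$.

Let $R_\lambda=1-\chi(D/\lambda)$. The spectrum of $|\ell|^4\ell$ lies within $B/10$ of $\zeta_{j-1}$. So we may replace $b$ by $R_{B/8}b$ in $(1-\Pi_j)(b|\ell|^4\ell)$. By \eqref{structure},
$$\|(1-\Pi_j)(b|\ell|^4\ell)\|_2\lesssim B^{-1}\|\ell\|_\infty^5\,\|R_{B/8}(q|\phi|^2)\|_2 .$$
The spectrum of $|\ell|^2$ lies in $[-B/25,B/25]$, so we may replace $q$ by $R_{B/100}q$ in $R_{B/8}(q|\ell|^2)$. The bound on the variation of $q$ gives $\|R_\lambda q\|_2^2\le\|R_\lambda q\|_\infty\|R_\lambda q\|_1\lesssim\lambda^{-1}$. Therefore
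$$\|R_{B/8}(q|\phi|^2)\|_2\lesssim B^{-1/2}\|\ell\|_\infty^2+(\|\ell\|_\infty+\|h\|_\infty)\|h\|_2 .$$
Finally,
$$B^{-1}\|\ell\|_\infty^5\|h\|_\infty\lesssim B^{-1}\|\ell\|_\infty^6+\|h\|_\infty^4 .$$
This is clear if $\|h\|_\infty\le\|\ell\|_\infty$, and otherwise it follows from $\|\ell\|_\infty^2\lesssim B$. Integration in time gives \eqref{estf}.
\end{proof}

\begin{Prop}[Long time estimate]\label{proplong}
There is $A_0$ such that, if $A\ge A_0$ satisfies \eqref{condA}, then
\begin{equation}\label{long}
E_{j_*}(J)\lesssim1,\qquad K\lesssim W_{j_*}(J)\lesssim\sup_Jd(\ell_{j_*})\lesssim A^{1/2}+A\,\omega(A^{1/2}).
\end{equation}
The constants and $A_0$ do not depend on $n$ or $A$.
\end{Prop}

\begin{proof}
Let $W=W_{j_*}(J)$, which is finite.

\smallskip
{\bf step 1} Subdivision. Let $\delta>0$ be small, and let $j\le j_*$. By \eqref{tail}, there is $\delta'=\delta'(\delta)>0$ such that $\tau_j,\tau_{j-1}\le\delta$ on every $I_k$ with $N_k\le\delta'B_j$. There are at most $K/(\delta'B_j)$ other intervals $I_k$. By \eqref{trivial}, each of them contributes $O(1)$ to $E_j(J)$.

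We cut the rest of $J$ into at most
$$E_{j-1}(J)+E_{j-2}(J)+C_\delta\Big(1+\frac{K+W}{B_j}\Big)$$
intervals, on each of which $\zeta_j,\zeta_{j-1},\zeta_{j-2}$ are constant and
$$\tau_j,\tau_{j-1}\le\delta,\qquad E_{j-1}+E_{j-2}\le1,\qquad W_{j_*}\le\delta^2B_j .$$
On such an interval, we use \eqref{trivial} and Lemma \ref{lemstep}. The bound \eqref{este} at level $j-1$ gives $e_{j-1}\lesssim\delta$. Then \eqref{estf} gives $f_j\lesssim\delta$, and \eqref{esta}, \eqref{este} give $E_j\lesssim\delta$. Summing over the intervals,
$$E_j(J)\le C\delta\big(E_{j-1}(J)+E_{j-2}(J)\big)+C_\delta\frac{A+W}{B_j},$$
with $C$ independent of $\delta$. The number $X=\sup_{j\le j_*}B_jE_j(J)$ is finite by \eqref{trivial}. It satisfies $X\le C'\delta X+C_\delta(A+W)$. We fix $\delta$ small and conclude that
\begin{equation}\label{lts}
E_{j_*}(J)\lesssim1+W/A .
\end{equation}

{\bf step 2} Monotonicity. Let $v=\ell_{j_*}=\chi(D/A)\phi$. By \eqref{tail} and $N_k\le1$, we have on $I_k$
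$$\|\phi-v\|_2\le\omega(A/2),\qquad d(v)\le\|(\pa_x-i\xi_k)v\|_2\lesssim A^{1/2}+A\,\omega(A^{1/2}).$$
So Lemma \ref{lemcoer} applies for $A$ large. Its error term $r=(F-b|v|^4v)-(1-\Pi_{j_*})F$ satisfies $\|r\|_{L^1L^2}\lesssim E_{j_*}(J)$. We integrate over $J$ and use \eqref{gn}, the bound $|\M(v)|\lesssim d(v)$ and \eqref{lts}:
$$W\lesssim\sup_Jd(v)\,\Big(1+\frac WA\Big).$$
Since $\sup_Jd(v)=o(A)$, the last term is absorbed for $A$ large. This gives the upper bounds in \eqref{long}.

For the lower bound, note that for $t\in I_k$ and $A$ large, $v(t)$ has mass $\gtrsim1$ in an interval of length $\lesssim N_k^{-1}$. Thus $\|v(t)\|_\infty^2\gtrsim N_k$, and $W\gtrsim\sum_{k<n}N_k^3|I_k|\gtrsim K$.
\end{proof}

\subsection{Proof of Proposition \ref{propmain}}\label{secend}

\mbox{}

{\bf step 1} The case $\sum N_k=\infty$. By \eqref{param}, $|\xi_k|\lesssim1+K$ for $k<n$. For large $n$, we can therefore satisfy \eqref{condA} with $A\sim K$. Then \eqref{long} gives $K=o(K)$ as $n\to\infty$, which is absurd.

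From now on $\sum N_k<\infty$. Then $N_k\to0$ and $\xi_k$ converges. After a Galilean transform, $\xi_k\to0$.

\smallskip
{\bf step 2} Gain of regularity. For $j$ large, $A=B_j$ satisfies \eqref{condA} for all $n$. For such $j$ we have $\zeta_j=0$, and we now take all quantities on $[0,\infty)$. Set
$$z_j=B_j^{-1}\|\pa_x\ell_j\|_{L^\infty L^2}.$$
By \eqref{tail}, $z_j\to0$ and $\tau_j\to0$ as $j\to\infty$. By \eqref{long}, $E_j\lesssim1$ and $W_j\lesssim B_jz_j$. Then \eqref{este}, \eqref{estf} and \eqref{esta} show in turn that $e_j$, $f_j$ and $a_j$ tend to $0$.

For fixed large $j$, \eqref{tail} gives $\|h_j(t)\|_2\to0$ as $t\to\infty$. Integrating the equation for $h_j$ backwards from $t=+\infty$, we obtain $\tau_j\le f_j$. Hence $e_j=o(1)f_j$ by \eqref{este}. Since $\|\ell_j\|_\infty^2\lesssim B_jz_j$, the bound \eqref{estf} becomes
\begin{equation}\label{rec}
f_j\le o(1)f_{j-1}+Cz_{j-1}^{3/2}.
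\end{equation}
Moreover $\ell_j=\ell_{j-1}+\Pi_jh_{j-1}$, so $z_j\le\frac1{100}z_{j-1}+2f_{j-1}$. Therefore
$$z_j+200f_j\le\Big(\frac1{100}+o(1)\Big)(z_{j-1}+200f_{j-1}).$$
It follows that $z_j\lesssim B_j^{-5/6}$. Then \eqref{rec} gives $\tau_j\le f_j\lesssim B_j^{-5/4}$.

Consequently $\ell_j\to\phi$ in $H^1$, uniformly on $[0,\infty)$. For fixed $j$, \eqref{tail} gives $\|\pa_x\ell_j(t)\|_2\to0$ as $t\to\infty$. So $\phi$ is bounded and continuous in $H^1$, and
\begin{equation}\label{decay}
\|\pa_x\phi(t)\|_2\to0\quad\mbox{as }t\to\infty .
\end{equation}

{\bf step 3} The sign of $\M$. From now on, $\rho,p,\nu$ and $m$ refer to $\phi$. Apply Lemma \ref{lemcoer} to $v=\ell_j$ on $[t,T]$, and let $j\to\infty$. The error term disappears, since $d(\ell_j)$ is bounded and $E_j\to0$. Then let $T\to\infty$ and use \eqref{decay}:
$$\M(\phi(t))\le-c\int_t^\infty\|\pa_x\rho\|_2^2 .$$
On the other hand, $(i\pa_t+\pa_x^2-V)\pa_x\phi=\phi\,\pa_xV$. By \eqref{structure} and \eqref{gn},
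$$\|\phi\,\pa_xV\|_2\lesssim\|\rho\|_\infty^{3/2}\|\pa_x\rho\|_2+\|\rho\|_\infty^3\lesssim\|\pa_x\rho\|_2^2 .$$
As $V$ is real, the $L^2$ estimate for this equation and \eqref{decay} give $\|\pa_x\phi(t)\|_2\lesssim\int_t^\infty\|\pa_x\rho\|_2^2$. So there is $c_0>0$ such that
\begin{equation}\label{sign}
\M(\phi(t))\le-c_0\|\pa_x\phi(t)\|_2\qquad\mbox{for all }t\ge0 .
\end{equation}

{\bf step 4} The width. Let $\Phi(s)=\log(1+s/\e)-L(m)s$. This concave function vanishes at $0$ and at $m$, so $\Phi(\nu)\ge0$. Since $\pa_t\nu=-2p$, we have for $R>0$
\begin{equation}\label{width}
\begin{split}
\frac d{dt}\int_{-R}^R\Phi(\nu)\,dx&=2\int_{-R}^R\Big(L-\frac1{\e+\nu}\Big)p\\
&\le2\M(\phi)+C\|\phi\|_{L^2(|x|>R)}\|\pa_x\phi\|_2 .
\end{split}
\end{equation}
Let $\lambda(T)=\int_0^T\|\pa_x\phi\|_2\,dt$. By the Gagliardo--Nirenberg inequality and step 2,
$$1=S(\phi;I_k)\lesssim\int_{I_k}\|\pa_x\phi\|_2^2\lesssim\int_{I_k}\|\pa_x\phi\|_2 .$$
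So $\lambda(T)\to\infty$. The local conservation of mass, tested against $1-\chi(2x/R)$, gives for $t\le T$
$$\|\phi(t)\|^2_{L^2(|x|>R)}\le\|\phi(0)\|^2_{L^2(|x|>R/2)}+C\frac{\lambda(T)}R .$$
Take $R=\Gamma\lambda(T)$, with $\Gamma$ a large fixed constant. For $T$ large, the last term of \eqref{width} is at most $c_0\|\pa_x\phi\|_2$ on $[0,T]$. By \eqref{sign},
$$0\le\int_{-R}^R\Phi(\nu(T))\le\int_{-R}^R\Phi(\nu(0))-\frac{c_0}\Gamma R .$$
But $\Phi(\nu(0,x))\to0$ as $|x|\to\infty$, so the integral on the right is $o(R)$. This is a contradiction for $T$ large, and Proposition \ref{propmain} is proved.\qed

\section{Proof of the main theorems}\label{secproof}

We work with $\gamma=-1$ and with the solution $\phi$ of \eqref{gauged} with datum $\G u_0$. For $u_0\in L^2$, we define $u=\G^{-1}\phi$. By Lemma \ref{lemgauge}, this is the unique $H^1$ solution of \eqref{raman} when $u_0\in H^1$. Constants depend on $M,\alpha,\beta$.

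\begin{proof}[Proof of Theorem \ref{thmscat}]
Let $\alpha=0$. If $\sigma=0$, then $\phi$ is a free solution. If $\sigma>0$, then $\phi$ is a $\Lambda$-solution for some $\Lambda=\Lambda(M,\sigma)$, with
$$b=\sigma(1+\nu_\phi)^{-2},\qquad q=2\sigma(1+\nu_\phi)^{-3}.$$
Indeed $q$ is monotone in $x$, so its variation is at most $2\sigma$. If $\sigma<0$, then $\phi(t,-x)$ is a $\Lambda$-solution in the same way. By Proposition \ref{propmain} and \eqref{strich}, $\phi$ is global in all cases, and
\begin{equation}\label{globalbound}
\|\phi\|_{L^6(\R^2)}+\|\phi\|_{L^4(\R,L^\infty)}\le C .
\end{equation}
The $L^6$ bound on $u$ follows from $|u|\le|\phi|$. The bound on $\pa_xu$ follows from \eqref{hone} and Lemma \ref{lemgauge}.

Since $\F(\phi)\in L^1(\R,L^2)$, there is $\phi_+\in L^2$ such that $\phi(t)=e^{it\pa_x^2}\phi_++o_{L^2}(1)$ as $t\to+\infty$. Recall that, for every $f\in L^2$,
$$e^{it\pa_x^2}f=\mathcal T_t\hat f+o_{L^2}(1),\qquad\mathcal T_tg(x)=(2it)^{-1/2}e^{ix^2/4t}g(x/2t).$$
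For $t>0$, $\mathcal T_t$ commutes with $\G^{-1}$. Hence $u(t)=e^{it\pa_x^2}u_++o_{L^2}(1)$, where $\hat u_+=\G^{-1}\hat\phi_+$. Negative times follow by time reversal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmglobal}]
Let $s$ belong to the lifespan of $\phi$. Let $\psi$ solve \eqref{gauged} with $\alpha$ replaced by $0$ and with $\psi(s)=\phi(s)$. It satisfies \eqref{globalbound}. Let $J\ni s$ be an interval in the lifespan of $\phi$ on which $\|\phi-\psi\|_{L^4L^\infty}\le1$. On $J$,
$$\big\||\phi|^3\big\|_{L^1L^2}\le|J|^{1/2}\|\phi\|_{L^4L^\infty}^2\|\phi\|_{L^\infty L^2}\le C|J|^{1/2}.$$
By \eqref{lip} for the quintic term, Gronwall's lemma and the Strichartz estimate,
$$\|\phi-\psi\|_{L^\infty(J,L^2)}+\|\phi-\psi\|_{L^4(J,L^\infty)}\le C|J|^{1/2}.$$
A continuity argument now gives $\tau>0$, independent of $s$, such that $\phi$ exists on $[s-\tau,s+\tau]$ with $L^4L^\infty$ norm at most $C$. So $\phi$ is global, and $\int_{-T}^T\|\phi\|_\infty^4\le C(1+T)$. The exponential bound follows from \eqref{hone}. The Lipschitz dependence in $L^2$ follows from \eqref{lip} and Gronwall's lemma. Lemma \ref{lemgauge} transfers both statements to $u$.
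\end{proof}

\begin{proof}[Proof of Proposition \ref{propcoherent}]
Here we normalize $\gamma=1$. Apply \eqref{identity} to $v=u$, with $r=0$, $V=\pa_x\rho-\alpha\rho-\beta\rho^2$ and arbitrary $\e$. We have $\int V\pa_x\rho=\|\pa_x\rho\|_2^2$. By \eqref{gn},
$$\int(\pa_xw)^2-\int V\pa_xw\ge-\frac14\|V\|_2^2\ge-C_0\big(1+\|\pa_x\rho\|_2^2\big),$$
where $C_0$ does not depend on $\e$. Hence
$$(L-C_0)\int_0^t\|\pa_x\rho\|_2^2\le C_0t+C_\e\big(d(u(t))+d(u_0)\big).$$
This holds for $H^3$ solutions, and extends to $H^1$ solutions by continuous dependence. Take $t=t_n$ and divide by $t_n$. Let $n\to\infty$ and then $\e\to0$, so that $L\to\infty$. We obtain $\int_0^{t_n}\|\pa_x\rho\|_2^2=o(t_n)$. The two estimates follow from \eqref{shift} and \eqref{gn}. For a nonzero precompact orbit, $d(u(t))$ would be bounded above and $\|u(t)\|_\infty$ bounded below, which is therefore impossible.
\end{proof}

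\section*{Appendix A}

We prove Lemma \ref{lemdec}. Write $N(z)=|z|^4z$.

\smallskip
{\bf step 1} A compactness property. {\it If $\kappa_n\rightharpoonup0$ weakly-$*$ in $L^\infty(\R^2)$ and $H\in L^1L^2$, then $\D(\kappa_nH)\to0$ in $L^6(\R^2)$.}

By the Strichartz estimates and density, we may assume that $H$ is bounded and supported in a compact set $\Omega$. By local smoothing, $f\mapsto e^{is\pa_x^2}f$ is compact from $L^2(\R)$ to $L^2(\Omega)$. Its adjoint is also compact, so $\int_{-\infty}^te^{-is\pa_x^2}(\kappa_nH)\,ds\to0$ in $L^2$ for each $t$. The convergence is uniform in $t$ by equicontinuity. Thus $\D(\kappa_nH)$ tends to $0$ in $L^\infty L^2$. It is bounded in $L^4L^\infty$, and the claim follows by interpolation.

\smallskip
{\bf step 2} The remainder. Let $b_n^j$ be the coefficient in the equation of $(g_n^j)^{-1}\phi_n$, extended by zero, and let $b^j$ be its weak-$*$ limit. Fix $l$ and set
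$$U_n^j=g_n^jU^j,\qquad R_n=\phi_n-\sum_{j\le l}U_n^j,\qquad r_n=\psi_n-\sum_{j\le l}g_n^j\psi^j .$$
The Duhamel formulas of Lemma \ref{lemweak} give
$$R_n=r_n+\D\Big(b_n\Big[N(\phi_n)-\sum_{j\le l}N(U_n^j)\Big]\Big)+\sum_{j\le l}g_n^j\,\D\big((b_n^j-b^j)N(U^j)\big).$$
Each $N(U^j)$ belongs to $L^1L^2$ by the Strichartz estimates. So the last sum tends to $0$ in $L^6$ by step 1.

The sequence $(g_n^j)^{-1}\phi_n-U^j$ is bounded in $L^6$ and tends to $0$ in $L^3_{loc}$. With \eqref{ortho}, this gives $\|R_nU_n^j\|_{L^3}\to0$. We now use
$$\Big|N\Big(\sum z_i\Big)-\sum N(z_i)\Big|\le C_l\sum_{i\ne k}|z_iz_k|\,|z_k|^3$$
for the decomposition $\phi_n=R_n+\sum_{j\le l}U_n^j$. It shows that
$$N(\phi_n)-\sum_{j\le l}N(U_n^j)=N(R_n)+o_{L^{6/5}}(1).$$
Let $X_n(t)=\|R_n\|_{L^6((-\infty,t)\times\R)}$. By the Strichartz estimates,
$$X_n(t)\le\|r_n\|_{L^6}+CX_n(t)^5+o(1)\qquad\mbox{as }n\to\infty,$$
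uniformly in $t$, with $C$ independent of $l$. The function $X_n$ is continuous and vanishes at $-\infty$. For $l$ large, we deduce that $\limsup_n\|R_n\|_{L^6}\le2\limsup_n\|r_n\|_{L^6}$. By \eqref{profiles}, this tends to $0$ as $l\to\infty$.

\smallskip
{\bf step 3} Conclusion. By step 2 and \eqref{ortho},
$$\Sigma=\lim_{l\to\infty}\lim_{n\to\infty}\sum_{j\le l}S(U_n^j;J_n)=\sum_jS(U^j;J^j).$$
Lemma \ref{lemdec} is proved.\qed

\end{document}
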